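\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title{Scattering phases of convex bodies at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the rate at which the scattering phases of a convex body $K\subset\R^d$, $d\ge3$, tend to zero at a fixed wave number $k$. In three dimensions, $\sqrt j\,\delta_j^{1/(2\sqrt j)}\to ek\,\cC(K)/2$, where $\log\cC(K)$ is an energy of a function of complex null directions. The result holds for sound-soft and sound-hard obstacles, for penetrable scatterers, and for both sequences of phases of a perfect conductor. For ellipsoids the constant is an explicit integral.
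\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the spectrum of the scattering matrix at one frequency. Let $K\subset\R^d$ be compact and convex, with non-empty interior, and let $k>0$. If $K$ is a sound-soft obstacle, an incident wave $v$ produces the total field $u=v+u^s$, where
\begin{equation}\label{bvp}
\left\{\begin{array}{l}
\Delta u+k^2u=0\quad\text{in }\R^d\setminus K,\\
u|_{\partial K}=0,\qquad u^s\text{ is outgoing}.
\end{array}\right.
\end{equation}
The scattering matrix is a unitary operator on $L^2(\Sp^{d-1})$. Apart from finitely many, its eigenvalues other than $1$ are $e^{-2i\delta_j}$ with $\delta_1\ge\delta_2\ge\dots>0$. For a ball of radius $R$, separation of variables gives
\begin{equation}\label{ball}
\delta_j=\Big(\frac{ekR+o(1)}{2\ell_j}\Big)^{2\ell_j},\qquad
\ell_j:=\Big(\frac{(d-1)!}{2}\,j\Big)^{1/(d-1)}.
\end{equation}
Our aim is to prove such a law for every $K$, and to identify the length that replaces $R$.

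The phases enter the spectral duality of Eckmann and Pillet \cite{EP}. They give the eigenvalues of the far field operator, by which one divides in the factorization method \cite{KG}. For a perfect conductor they describe the characteristic modes of antenna theory \cite{HM}. For potentials with power-like decay their asymptotics were found by Birman and Yafaev \cite{BY}. For compact scatterers the phases decay faster than any power, and the symbol calculus does not see them.

In the plane, problems of this kind are governed by logarithmic capacity. This was shown by Filonov and Pushnitski \cite{FP} for Toeplitz operators in the Fock space. Recently Pelekanos and Leem \cite{PL} obtained the capacity law for the far field operator of a class of planar analytic impedance obstacles, including the convex ones. They use Faber polynomials and Vekua's transform. For general planar obstacles they give bounds in terms of the inradius and the circumradius.

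For $d\ge3$, sharp results for the related Toeplitz operators are available under radial symmetry of the symbol or of its support; see Rozenblum \cite{Ro} and Bruneau and Raikov \cite{BR}. For other shapes one can compare with inscribed and circumscribed balls. To our knowledge, neither the value nor the existence of the constant in \eqref{ball} was known for non-spherical bodies.

The planar arguments depend on conformal maps or on products of polynomials, and products of harmonic polynomials are not harmonic. We multiply the dual objects instead. These are measures on $K$, tested against $(\zeta\cdot x)^n$ with $\zeta\cdot\zeta=0$, and convexity allows us to convolve them. This yields directional Chebyshev constants, in the spirit of Zakharyuta \cite{Za}; harmonic Chebyshev constants were studied by Skiba and Zakharyuta \cite{SZ}. The results of Finski \cite{F} and of Berman and Boucksom \cite{BB} then apply. A second difficulty is that harmonics of about $n/\log n$ different degrees near $n$ produce phases of the same size. We separate these degrees by dilations. For Maxwell's equations there is a third one: the relevant quadratic form is indefinite. We split the incident fields into two classes, in which the electric or the magnetic part dominates.

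Section 2 describes the scattering problems and states the result. The Chebyshev constants are constructed in Section 3. Section 4 gives the asymptotics of the Herglotz operator and treats acoustic scatterers, and Section 5 treats perfect conductors. In Section 6 we compute the constant. A compactness lemma for Maxwell's equations is proved in Appendix A.

\section{Scattering problems and the main result}
From now on $d\ge3$, and $K$ is a \emph{convex body}, that is, a compact convex set with non-empty interior. Its boundary is Lipschitz, with outer normal $\nu$. No further smoothness is assumed. We consider four problems.
\begin{itemize}
\item[(D)] The sound-soft problem \eqref{bvp}.
\item[(N)] The sound-hard problem, with $\partial_\nu u=0$ on $\partial K$.
\item[(P)] The equation $-\Delta u+Vu=k^2u$ in $\R^d$. Here $V\in L^\infty$ is real and vanishes outside $K$. For some $c>0$, either $V\ge c$ or $V\le-c$ in the part of $K$ near $\partial K$.
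\item[(M)] For $d=3$, the perfect conductor problem
\[
\curl E=ikH,\quad \curl H=-ikE\quad\text{in }\R^3\setminus K,\qquad \nu\times E|_{\partial K}=0 .
\]
\end{itemize}

\noindent\textbf{Notations.} Translations change neither the phases nor the constants defined below. We therefore assume $\{|x|\le r_0\}\subset K\subset\{|x|\le r_1\}$ with $r_0>0$. We write $\|\cdot\|_K$ for the maximum norm on $K$. The surface measure $d\theta$ on $\Sp^{d-1}$ is normalized to have mass one, and $\|\cdot\|$ is the norm of $L^2(\Sp^{d-1})$.

Let $\cH_n$ be the space of complex homogeneous harmonic polynomials of degree $n$. Let $\cH_{<n}$ and $\cH_{\le n}$ be the corresponding sums. Then
\[
h_n:=\dim\cH_n\sim\frac{2n^{d-2}}{(d-2)!},\qquad
D_n:=\dim\cH_{\le n}=\frac{2n^{d-1}}{(d-1)!}+O(n^{d-2}).
\]
For $p\in\cH_n$ put
\[
[p]=\min\{\|p+w\|_K:\ w\in\cH_{<n}\}.
\]
Orthogonality on $|x|=r_0$ and the bound $|p|\le\sqrt{h_n}\,\|p\|$ on $\Sp^{d-1}$ give
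\begin{equation}\label{trivial}
r_0^n\|p\|\le[p]\le\|p\|_K\le r_1^n\sqrt{h_n}\,\|p\|.
\end{equation}
Let $\cN=\{\zeta\in\C^d:\zeta\cdot\zeta=0\}$. Let $\Sigma\subset\cN$ consist of the vectors whose real and imaginary parts are orthonormal. The quotient of $\Sigma$ by the unit circle is the smooth quadric $Q\subset\C\mathbb P^{d-1}$. On $Q$ we use $dd^c=\frac i\pi\partial\bar\partial$ and $\omega=dd^c\log|\zeta|$, so that $\int_Q\omega^{d-2}=2$. A continuous function $\varphi$ on $Q$ is $\omega$-plurisubharmonic if $\omega+dd^c\varphi\ge0$. Its normalized Monge--Amp\`ere energy is
\begin{equation}\label{energy}
\cE(\varphi)=\frac1{2(d-1)}\sum_{j=0}^{d-2}\int_Q\varphi\,(\omega+dd^c\varphi)^j\wedge\omega^{d-2-j}.
\end{equation}

\noindent\textbf{The scattering matrix.} We recall some standard facts; see \cite{CK,KH,M,Y}. For every $k>0$, each of the four problems has a unique outgoing solution of locally finite energy, which depends continuously on the data. In the scalar problems take the incident wave
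\[
v_g(x)=\int_{\Sp^{d-1}}e^{ikx\cdot\theta}g(\theta)\,d\theta .
\]
Extend $u$ by zero to $K$ in cases (D) and (N). Then $f=-(\Delta+k^2)u$ is a distribution supported in $K$. The scattering matrix is
\begin{equation}\label{S}
(Sg)(\theta)=g(\theta)+i\kappa\,\langle f,e^{-ikx\cdot\theta}\rangle ,
\end{equation}
where $\kappa>0$ depends only on $d$ and $k$.

In case (M), $g$ belongs to the space $L^2_t(\Sp^2)$ of tangential fields, and the incident field is $(E_g,H_g)=(v_g,v_{\theta\times g})$. Formula \eqref{S} holds with $f=ik(\nu\times H)\,dS|_{\partial K}$, after taking the tangential part.

In all cases $S$ is unitary and $S-I$ is compact. We write its eigenvalues other than $\pm1$, with multiplicity, as
\[
e^{2i\delta_j^+}\ \text{ and }\ e^{-2i\delta_j^-},\qquad \pi/2>\delta_1^\pm\ge\delta_2^\pm\ge\dots>0 .
\]

\noindent\textbf{Main result.} The length that replaces the radius is the following.

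\begin{definition}
For $\zeta\in\Sigma$ let
\[
\varphi_K(\zeta)=\lim_{n\to\infty}\frac1n\log\,[(\zeta\cdot x)^n],
\qquad\text{and set}\qquad \cC(K)=\exp\cE(\varphi_K).
\]
\end{definition}

Lemma \ref{lem_phi} shows that the limit exists and is a Lipschitz $\omega$-plurisubharmonic function on $Q$. Clearly $\cC(tK)=t\,\cC(K)$ for $t>0$.

\begin{theorem}\label{thm_main}
Let $K\subset\R^d$ be a convex body, $d\ge3$, and let $k>0$. In cases {\rm(D), (N), (P)} exactly one of the sequences $(\delta_j^+)$, $(\delta_j^-)$ is infinite. In case {\rm(M)} both are infinite. Each infinite sequence satisfies
\begin{equation}\label{law}
\lim_{j\to\infty}\ell_j\,(\delta_j^\pm)^{1/(2\ell_j)}=\frac{ek}{2}\,\cC(K),
\end{equation}
with $\ell_j$ as in \eqref{ball}.
\end{theorem}

For example, an oblate spheroid in $\R^3$ with semi-axes $a,a,c$, where $c<a$, has
\begin{equation}\label{oblate}
\cC(K)=a\exp\Big(-\frac12+\frac{c\,\arccos(c/a)}{2\sqrt{a^2-c^2}}\Big).
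\end{equation}

\begin{remark}
Inverting \eqref{law} gives a three-term formula for the number of modes above a noise level $e^{-\Lambda}$. As $\Lambda\to\infty$, the number of $j$ with $\delta_j^\pm>e^{-\Lambda}$ is
\[
\frac{2}{(d-1)!}\Big(\frac{\Lambda}{2\log\Lambda}\Big)^{d-1}
\Big(1+(d-1)\frac{\log\log\Lambda+\log(ek\,\cC(K))+o(1)}{\log\Lambda}\Big).
\]
\end{remark}

\section{Harmonic polynomials and null vectors}
Let $R_n$ be the space of restrictions to $\cN$ of homogeneous polynomials of degree $n$. It has dimension $h_n$ and is the space $H^0(Q,\mathcal O(n))$. The polynomials $(\zeta\cdot x)^n$, $\zeta\in\cN$, span $\cH_n$. Hence we can identify the dual of $\cH_n$ with $R_n$, by sending a functional $l$ to $f(\zeta)=l((\zeta\cdot x)^n)$.

Let $N_n$ be the norm on $R_n$ dual to $[\,\cdot\,]$. By the theorems of Hahn--Banach and Riesz, $N_n(f)$ is the least total variation of a complex measure $\mu$ on $K$ such that, for all $\zeta\in\cN$,
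\begin{equation}\label{moments}
\int(\zeta\cdot x)^j\,d\mu=0\quad(0\le j<n),\qquad \int(\zeta\cdot x)^n\,d\mu=f(\zeta).
\end{equation}
Put $\gamma_n=n^ne^{-n}/n!\sim(2\pi n)^{-1/2}$ and $\tilde N_n=N_n/\gamma_n$.

\begin{lemma}\label{lem_sub}
If $f\in R_n$, $f'\in R_m$ and $n,m\ge1$, then $\tilde N_{n+m}(ff')\le\tilde N_n(f)\tilde N_m(f')$.
\end{lemma}
\begin{proof}
Let $\mu,\mu'$ be minimal measures for $f,f'$. Let $\mu''$ be the image of $\mu\otimes\mu'$ under $(x,y)\mapsto(nx+my)/(n+m)$. Since $K$ is convex, $\mu''$ is a measure on $K$. Its total variation is at most $N_n(f)N_m(f')$. By the binomial formula, $\int(\zeta\cdot x)^jd\mu''$ vanishes for $j<n+m$. For $j=n+m$ it equals
\[
\binom{n+m}{n}\frac{n^nm^m}{(n+m)^{n+m}}\,f(\zeta)f'(\zeta)=\frac{\gamma_n\gamma_m}{\gamma_{n+m}}\,f(\zeta)f'(\zeta).
\]
The claim follows from \eqref{moments}.
\end{proof}

\begin{lemma}\label{lem_phi}
The limit defining $\varphi_K$ exists uniformly on $\Sigma$, and $\varphi_K$ is Lipschitz and $\omega$-plurisubharmonic on $Q$. Moreover,
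\begin{equation}\label{easy}
|f(\zeta)|\le e^{n\varphi_K(\zeta)}\tilde N_n(f),\qquad f\in R_n,\ \zeta\in\Sigma .
\end{equation}
\end{lemma}
\begin{proof}
By duality,
\[
T_n(\zeta):=\gamma_n[(\zeta\cdot x)^n]=\max\{|f(\zeta)|:\ \tilde N_n(f)\le1\}.
\]
On $\Sigma$ we have $0<T_n\le r_1^n$, and Lemma \ref{lem_sub} gives $T_{n+m}\ge T_nT_m$. By Fekete's lemma, $n^{-1}\log T_n$ converges pointwise to its supremum. This proves the existence of $\varphi_K$ and \eqref{easy}.

For $U\in SO(d)$, replacing $\zeta$ by $U\zeta$ has the same effect on $T_n$ as replacing $K$ by $U^{-1}K$. By convexity, $U^{-1}K\subset(1+\|U-I\|r_1/r_0)K$. Therefore
\[
T_n(U\zeta)\le(1+\|U-I\|r_1/r_0)^n\,T_n(\zeta).
\]
Since $SO(d)$ acts transitively on $\Sigma$, the functions $n^{-1}\log T_n$ are uniformly Lipschitz there. Hence they converge uniformly. On $\cN\setminus\{0\}$ each of them is a continuous supremum of functions $n^{-1}\log|f|$, so it is plurisubharmonic. The same holds for the limit. This says that $\varphi_K$ is $\omega$-plurisubharmonic.
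\end{proof}

For a continuous real function $\psi$ on $Q$ put
\[
\|f\|_{n,\psi}=\max_\Sigma|f|e^{-n\psi},\qquad f\in R_n .
\]
For two sequences of norms, the sign $\approx$ will mean that their ratio is $e^{o(n)}$, uniformly over non-zero vectors. Given the two lemmas above, the next one is a case of Finski's theorem on submultiplicative norms \cite[Theorem 1.1]{F}. We give a direct proof.

\begin{lemma}\label{lem_sup}
$N_n\approx\|\cdot\|_{n,\varphi_K}$.
\end{lemma}
\begin{proof}
One inequality is \eqref{easy}. For the other, fix $\eps>0$ and choose $m$ with $T_m>e^{m(\varphi_K-\eps)}$ on $\Sigma$. By compactness there are homogeneous polynomials $f_1,\dots,f_s$ of degree $m$ such that
\begin{equation}\label{cover}
\tilde N_m(f_i)\le1,\qquad \max_i|f_i|\ge e^{m(\varphi_K-\eps)}\quad\text{on }\Sigma .
\end{equation}
Choose $\eta>0$ with $\tilde N_1(\eta\zeta_j)\le1$ for all $j$. Put
\[
F=(\eta\zeta_1,\dots,\eta\zeta_d,f_1,\dots,f_s),\qquad P=\{\zeta\in\cN:\ \max_i|F_i(\zeta)|<1\}.
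\]
The map $F$ identifies $P$ with a closed analytic subset of the open unit polydisc in $\C^{d+s}$. By Cartan's Theorem B, every holomorphic function $f$ on $P$ equals $G\circ F$, where $G=\sum c_\beta z^\beta$ is holomorphic in the polydisc. By the open mapping theorem we can choose $G$ bounded by $C\sup_P|f|$ on the closed polydisc of radius $e^{-\eps}$, with $C$ independent of $f$. Then $|c_\beta|\le Ce^{\eps|\beta|}\sup_P|f|$.

Let $f\in R_n$. Comparing powers of $t$ in $f(t\zeta)=G(F(t\zeta))$, we see that $f$ is the sum of those terms $c_\beta F^\beta$ which have degree $n$ in $\zeta$. There are at most $(n+1)^{d+s}$ of them. Each has $|\beta|\le n$, and $\tilde N_n(F^\beta)\le1$ by Lemma \ref{lem_sub}.

Finally, if $t\zeta\in P$ with $\zeta\in\Sigma$, then $|t|e^{\varphi_K(\zeta)}<e^\eps$ by \eqref{cover}. Hence $\sup_P|f|\le e^{\eps n}\|f\|_{n,\varphi_K}$, and
\[
\tilde N_n(f)\le C(n+1)^{d+s}e^{2\eps n}\|f\|_{n,\varphi_K}.\qedhere
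\]
\end{proof}

By John's theorem there is a Hermitian norm $|\cdot|_n$ on $\cH_n$ with $|p|_n\le[p]\le\sqrt{2h_n}\,|p|_n$. Diagonalizing it, we obtain a basis $(e_{n,i})$ of $\cH_n$, orthonormal in $L^2(\Sp^{d-1})$, and real numbers $\xi_{n,i}$ such that
\begin{equation}\label{diag}
\sum_ie^{2n\xi_{n,i}}|c_i|^2\le\Big[\sum_ic_ie_{n,i}\Big]^2\le2h_n\sum_ie^{2n\xi_{n,i}}|c_i|^2 .
\end{equation}
By \eqref{trivial} there is $b$ such that $\log r_0$, $\log r_1$ and all $\xi_{n,i}$, $n\ge1$, lie in $[-b,b]$. Let $\sigma_n$ be the probability measure giving mass $1/h_n$ to each $\xi_{n,i}$.

\begin{proposition}\label{prop_sigma}
The measures $\sigma_n$ converge weakly to a probability measure $\sigma$ on $[-b,b]$, and $\int t\,d\sigma(t)=\log\cC(K)$.
\end{proposition}
\begin{proof}
Let $\mathcal B_n(\psi)$ be the unit ball of $\|\cdot\|_{n,\psi}$. The theorem of Berman and Boucksom \cite[Theorem A]{BB}, applied to $\mathcal O(1)$ on $Q$, states that
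\begin{equation}\label{BB}
\lim_{n\to\infty}\frac1{2nh_n}\log\frac{\vol\mathcal B_n(\psi)}{\vol\mathcal B_n(0)}
\end{equation}
exists for every continuous $\psi$. The limit is $\cE(\psi)$ if $\psi$ is $\omega$-plurisubharmonic. We apply this to truncated weights, as Chen and Maclean do in \cite{CM}.

Let $c_i$ be the coordinates of $f\in R_n$ in the basis dual to $(e_{n,i})$. By \eqref{diag} and Lemma \ref{lem_sup},
\[
\|f\|_{n,\varphi_K}\approx\Big(\sum e^{-2n\xi_{n,i}}|c_i|^2\Big)^{1/2}.
\]
For the unit ball in place of $K$, \eqref{trivial} shows that $[\,\cdot\,]$, $\|\cdot\|$ and the maximum norm are all equivalent in the sense of $\approx$. In particular the function $\varphi$ of the unit ball is zero. Lemma \ref{lem_sup} for the ball thus gives $\|f\|_{n,0}\approx(\sum|c_i|^2)^{1/2}$. For $s\in\R$ and $\psi=\min(\varphi_K,s)$ it follows that
\[
\|f\|_{n,\psi}=\max\big(\|f\|_{n,\varphi_K},e^{-ns}\|f\|_{n,0}\big)
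\approx\Big(\sum e^{-2n\min(\xi_{n,i},s)}|c_i|^2\Big)^{1/2}.
\]
So the expression in \eqref{BB} is $\int\min(t,s)\,d\sigma_n(t)+o(1)$, and these integrals converge for every $s$. The functions $\min(\cdot,s)$ span a dense subspace of $C[-b,b]$, which proves weak convergence. For large $s$ we have $\psi=\varphi_K$, which gives the mean.
\end{proof}

\section{Asymptotics of the Herglotz operator}
Let $s_1(K)\ge s_2(K)\ge\dots$ be the singular values of the Herglotz operator $g\mapsto v_g$ from $L^2(\Sp^{d-1})$ to $L^2(K)$. All cases of Theorem \ref{thm_main} will be reduced to the following statement.

\begin{theorem}\label{thm_herg}
For every convex body $K$,
\[
\lim_{j\to\infty}\ell_j\,s_j(K)^{1/\ell_j}=\frac{ek}2\,\cC(K).
\]
\end{theorem}

\begin{remark}\label{rk_red}
Put
\[
a_n=\Big(\frac k2\Big)^n\frac{\Gamma(d/2)}{\Gamma(n+d/2)}=\Big(\frac{ek}{2n}\Big)^ne^{o(n)} .
\]
If $D_n\le j\le D_{n+1}$, then $\ell_j=n+O(1)$. Since $s_j(K)$ decreases, it is enough to prove
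\begin{equation}\label{goal}
\lim_{n\to\infty}\frac1n\log\frac{s_{D_n}(K)}{a_n}=\log\cC(K).
\end{equation}
Note also that the limit in the theorem is unaffected by a constant factor in $s_j$, or by a fixed shift of the index.
\end{remark}

\subsection{Separating the degrees}
We first pass to harmonic functions. For $g=\sum g_m$ with $g_m\in\cH_m$, put
\[
w_g(x)=\sum_{m\ge0}i^ma_m\,g_m(x).
\]
Vekua's transform (see \cite{MHP}) is
\[
\cV w(x)=w(x)-\frac{k|x|}2\int_0^1\frac{t^{d/2-1}}{\sqrt{1-t}}\,J_1\big(k|x|\sqrt{1-t}\big)\,w(tx)\,dt .
\]
Integrating the power series of $J_1$, one finds that $\cV$ multiplies an element of $\cH_m$ by $\Gamma(\alpha+1)(2/(k|x|))^\alpha J_\alpha(k|x|)$, where $\alpha=m+d/2-1$. The Funk--Hecke formula therefore reads
\begin{equation}\label{vekua}
v_g=\cV w_g .
\end{equation}
Since $|J_1(y)|\le|y|/2$, on each ray from the origin $\cV-I$ is a Volterra operator with kernel bounded by $k^2r_1/4$. Thus $\|(\cV-I)^j\|\le(k^2r_1^2/4)^j/j!$ on $C(K)$, and $\cV$ is an isomorphism of $C(K)$.

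The next lemma isolates one degree among $o(n)$ neighbouring degrees at the cost $e^{o(n)}$.

\begin{lemma}\label{lem_sep}
Let $1\le r\le n/2$ be an integer, $J=\{n-r,\dots,n+r\}$ and $m\in J$. There is a linear operator $\Pi_m$ on $\cH_{\le n+r}$ such that
\[
\Pi_mw-w_m\in\cH_{<n-r},\qquad \|\Pi_mw\|_K\le(2e^3n/r)^{2r}\|w\|_K ,
\]
where $w_m$ is the homogeneous part of $w$ of degree $m$.
\end{lemma}
\begin{proof}
Let $z=e^{-1/n}$ and $Zw(x)=w(zx)$. The operator $Z$ does not increase $\|\cdot\|_K$, and it acts on $\cH_j$ as multiplication by $z^j$. Hence
\[
\Pi_m=\prod_{j\in J\setminus\{m\}}\frac{Z-z^j}{z^m-z^j}
\]
has the first property. The second follows from $|z^m-z^j|\ge e^{-2}|m-j|/n$ and $\prod_{j\in J\setminus\{m\}}|m-j|\ge(r!)^2\ge(r/e)^{2r}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_herg}}
Fix $\xi\in\R$ and $L>|\xi|+b$. For large $n$ put
\[
\tau_n=a_ne^{n\xi},\qquad r=\lceil Ln/\log n\rceil ,
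\]
and let $J$ be as in Lemma \ref{lem_sep}. The constant in that lemma is then $e^{o(n)}$. Since $a_{m+1}/a_m=k/(2m+d)$, we have, uniformly for $m\in J$,
\begin{equation}\label{ratio}
\log\frac{a_m}{a_n}=-ny_m+o(n),\qquad y_m:=(m-n)\frac{\log n}n .
\end{equation}
Define
\[
Y_n=\cH_{<n-r}\oplus\operatorname{span}\{e_{m,i}:\ m\in J,\ a_me^{m\xi_{m,i}}>\tau_n\}.
\]
We regard $Y_n$ as a subspace both of $L^2(\Sp^{d-1})$ and of $C(K)$. The theorem rests on two lemmas.

\begin{lemma}\label{lem_dim}
$\displaystyle \dim Y_n=D_n+\frac{nh_n}{\log n}\big(\log\cC(K)-\xi+o(1)\big)$.
\end{lemma}

\begin{lemma}\label{lem_est}
Uniformly in $g$,
\begin{align}
\|w_g\|_K&\ge\tau_ne^{-o(n)}\|g\|,&& g\in Y_n,\label{lower}\\
\min_{y\in Y_n}\|w_g-y\|_K&\le\tau_ne^{o(n)}\|g\|,&& g\in L^2(\Sp^{d-1}).\label{upper}
\end{align}
\end{lemma}

Let us deduce \eqref{goal} from them. If $\xi>\log\cC(K)$, then $\dim Y_n<D_n$ for large $n$. By \eqref{vekua} and \eqref{upper}, the distance in $L^2(K)$ from $v_g$ to $\cV Y_n$ is at most $\tau_ne^{o(n)}\|g\|$. Hence $s_{D_n}(K)\le\tau_ne^{o(n)}$. This is the upper bound in \eqref{goal}.

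If $\xi<\log\cC(K)$, then $\dim Y_n\ge D_n$ for large $n$. For $\eps>0$, interior estimates for the Helmholtz equation give $\|v_g\|_K\le C_\eps\|v_g\|_{L^2((1+\eps)K)}$. By \eqref{vekua} and \eqref{lower},
\[
s_{D_n}((1+\eps)K)\ge\tau_ne^{-o(n)} .
\]
Apply this to $K/(1+\eps)$ in place of $K$. The lower limit in \eqref{goal} is then at least $\log\cC(K)-\log(1+\eps)$, and we let $\eps\to0$.

\begin{proof}[Proof of Lemma \ref{lem_dim}]
By \eqref{ratio}, the condition $a_me^{m\xi_{m,i}}>\tau_n$ reads $\xi_{m,i}>\xi+y_m+\eps_{n,m}$, where $\eps_{n,m}\to0$ uniformly for $m\in J$. So
\[
\dim Y_n-D_n=\sum_{m\in J}h_m\Big(\sigma_m\big((\xi+y_m+\eps_{n,m},\infty)\big)-\mathbf 1_{\{y_m\le0\}}\Big).
\]
Here $h_m/h_n\to1$ uniformly. The points $y_m$ have spacing $(\log n)/n$, and the extreme ones tend to $\pm L$. After multiplication by $(\log n)/(nh_n)$, the sum is the integral of a uniformly bounded step function of $y$.

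By Proposition \ref{prop_sigma}, these step functions tend to $\sigma((\xi+y,\infty))-\mathbf 1_{\{y\le0\}}$ whenever $0<|y|<L$ and $\xi+y$ is not an atom of $\sigma$. By dominated convergence, and because $L>|\xi|+b$, their integrals tend to
\[
\int_{-L}^L\Big(\sigma((\xi+y,\infty))-\mathbf 1_{\{y\le0\}}\Big)dy=\int(t-\xi)\,d\sigma(t)=\log\cC(K)-\xi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_est}]
Let $g\in Y_n$, so that $w_g\in\cH_{\le n+r}$. For $m\in J$, \eqref{diag} and Lemma \ref{lem_sep} give
\[
\tau_n\|g_m\|\le a_m[g_m]\le\|\Pi_mw_g\|_K\le e^{o(n)}\|w_g\|_K .
\]
For $m<n-r$, orthogonality on $|x|=r_0$ gives $a_mr_0^m\|g_m\|\le\|w_g\|_K$. The sequence $a_mr_0^m$ is logarithmically concave and equals $1$ at $m=0$. At $m=n-r$ it is at least $a_ne^{(L-b)n-o(n)}$, by \eqref{ratio}. So for large $n$ it is at least $\tau_n$ in the whole range $0\le m\le n-r$. Summing over the at most $2n$ degrees proves \eqref{lower}.

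Now let $g$ be arbitrary. The terms of $w_g$ with $m<n-r$ belong to $Y_n$. For $m\in J$, let $g_m'$ be the component of $g_m$ orthogonal to $Y_n$. By \eqref{diag} there is a polynomial $p\in a_mg_m'+\cH_{<m}$ with
\[
\|p\|_K=a_m[g'_m]\le\sqrt{2h_m}\,\tau_n\|g\| .
\]
The polynomial $\Pi_mp$ differs from $a_mg'_m$ by an element of $\cH_{<n-r}$. Thus it differs from $a_mg_m$ by an element of $Y_n$, and $\|\Pi_mp\|_K\le\tau_ne^{o(n)}\|g\|$.

The terms with $m>n+r$ contribute at most $\|g\|\sum_{m\ge n+r}a_mr_1^m\sqrt{h_m}$. The ratio of consecutive terms of this series tends to zero. By \eqref{ratio} its sum is at most $a_ne^{(b-L)n+o(n)}\le\tau_n$. This proves \eqref{upper}, and Theorem \ref{thm_herg} follows.
\end{proof}

\subsection{Acoustic scatterers}
The operator $A=(S-S^*)/(2i)$ is compact and self-adjoint. Write its non-zero eigenvalues as $\pm\lambda_j^\pm$, where each sequence $\lambda^\pm_j>0$ is non-increasing. These numbers are a rearrangement of the $\sin2\delta_j^\pm$. For an infinite sequence, $\lambda_j^\pm=\sin2\delta_j^\pm$ when $j$ is large. It therefore suffices to prove Theorem \ref{thm_main} for $\lambda_j^\pm$. By \eqref{S},
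\begin{equation}\label{A}
(Ag,g)=\kappa\Real\langle f,\overline{v_g}\rangle .
\end{equation}

Call a bounded Hermitian form $q$ on a Hilbert space $X$ \emph{essentially positive} if $\liminf q(x_j)>0$ for every weakly null sequence of unit vectors. Then, for some $c>0$,
\begin{equation}\label{coercive}
q(x)\ge c\|x\|_X^2\quad\text{on a closed subspace of finite codimension.}
\end{equation}
Otherwise we could choose an orthonormal sequence with $q(x_j)<1/j$.

\begin{proof}[Proof of Theorem \ref{thm_main} in cases {\rm(D), (N), (P)}]
In cases (D) and (N), let $X$ be the space of $H^1$ solutions of the Helmholtz equation in the interior of $K$. Here
\[
\langle f,\bar v\rangle=\int_{\partial K}(u\,\partial_\nu\bar v-\bar v\,\partial_\nu u)\,dS .
\]
Let $B$ be an open ball containing $3K$. Green's formula and the boundary condition turn \eqref{A} into $(Ag,g)=\mp\kappa q(v_g)$, with the minus sign for (D), where
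\begin{align*}
q(v)={}&\int_K(|\nabla v|^2-k^2|v|^2)\,dx+\int_{B\setminus K}(|\nabla u^s|^2-k^2|u^s|^2)\,dx\\
&-\Real\int_{\partial B}\overline{u^s}\,\partial_\nu u^s\,dS .
\end{align*}
This form is bounded on $X$. Along a weakly null sequence the two $L^2$ terms tend to zero by Rellich's theorem. The integral over $\partial B$ tends to zero by interior regularity. So $q$ is essentially positive.

In case (P), let $X$ be the space of $L^2$ solutions of the Helmholtz equation in the interior of $K$. Now $f=-Vu$, and $(Ag,g)=-\kappa q(v_g)$ with
\[
q(v)=\int_KV|v|^2dx+\Real\int_KVu^s\bar v\,dx .
\]
Along a weakly null sequence, $v$ tends to zero locally uniformly in the interior of $K$, and $u^s$ tends to zero in $L^2(K)$. By the sign condition on $V$, either $q$ or $-q$ is essentially positive.

Let $\tilde s_j$ be the singular values of $g\mapsto v_g\in X$, and let $N$ be the codimension in \eqref{coercive}. By the min--max principle, $A$ has at most $N$ eigenvalues of one sign. The moduli $\lambda_j$ of those of the other sign satisfy
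\[
c\,\tilde s_{j+N}^{\,2}\le\lambda_j\le C\tilde s_j^{\,2}.
\]
Interior estimates give $s_j(K)\le\tilde s_j\le C_\eps s_j((1+\eps)K)$. Apply Theorem \ref{thm_herg} and let $\eps\to0$.
\end{proof}

\begin{remark}
The comparison of $\lambda_j$ with $\tilde s_j$ holds for any bounded Lipschitz scatterer with connected exterior. For such a scatterer, the upper limit in \eqref{law} is at most the value for its convex hull. The lower limit is at least the value for any convex body inside it. We do not prove that the limit exists without convexity.
\end{remark}

\section{Perfect conductors}
Let $d=3$. Let $X\subset L^2(K)^6$ be the closed subspace of pairs $(E^i,H^i)$ that solve Maxwell's equations in the interior of $K$. Each pair determines an outgoing field $(E^s,H^s)$ with $\nu\times E^s=-\nu\times E^i$ on $\partial K$. Every solution of Maxwell's equations satisfies $ik\dv(H\times\bar E)=k^2(|E|^2-|H|^2)$. Integrating this over $K$ and over $B\setminus K$, we obtain from \eqref{S}
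\[
(Ag,g)=\kappa\Real\Big(ik\int_{\partial K}\big(\nu\times(H_g+H^s)\big)\cdot\overline{E_g}\,dS\Big)=\kappa\,q(E_g,H_g),
\]
where $q$ is the bounded form on $X$ given by
\begin{align}\label{qM}
q(E^i,H^i)={}&k^2\int_K(|E^i|^2-|H^i|^2)\,dx+k^2\int_{B\setminus K}(|E^s|^2-|H^s|^2)\,dx\notag\\
&-\Real\Big(ik\int_{\partial B}(\nu\times H^s)\cdot\overline{E^s}\,dS\Big).
\end{align}
This is the exterior version of an identity of Zhou \cite[Section 5]{Zh}, who obtains a sign from it by using fields whose magnetic part dominates. We need two closed subspaces on which one part dominates, and we take the classical Debye classes
\[
X_+=\{(E^i,H^i)\in X:\ x\cdot H^i=0\},\qquad X_-=\{(E^i,H^i)\in X:\ x\cdot E^i=0\}.
\]

\begin{lemma}\label{lem_pm}
The form $\pm q$ is essentially positive on $X_\pm$.
\end{lemma}
\begin{proof}
We have $x\times\curl H^i=\nabla(x\cdot H^i)-H^i-(x\cdot\nabla)H^i$. On $X_+$ this gives $H^i+(x\cdot\nabla)H^i=ik\,x\times E^i$, and hence
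\[
H^i(x)=ik\int_0^1t\,x\times E^i(tx)\,dt .
\]
It follows that
\[
\|H^i\|_{L^2(K)}\le kr_1\int_0^1t^{-1/2}\|E^i\|_{L^2(tK)}\,dt .
\]
Take a weakly null sequence of unit vectors in $X_+$. For each $t<1$ the integrand tends to zero by interior regularity. So $\|H^i\|_{L^2(K)}\to0$ and $\|E^i\|_{L^2(K)}\to1$. By Lemma \ref{lem_A}, $H^s\to0$ in $L^2(B\setminus K)$. The last term of \eqref{qM} also tends to zero. Thus $\liminf q\ge k^2$. On $X_-$ the same argument applies with the electric and magnetic fields exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} in case {\rm(M)}]
The Hodge decomposition on the sphere is the orthogonal sum $L^2_t(\Sp^2)=G_+\oplus G_-$, where
\[
G_+=\{\nabla_{\Sp}\psi\},\qquad G_-=\{\theta\times\nabla_{\Sp}\psi\},
\]
and $\psi$ runs over the functions in $H^1(\Sp^2)$ with mean zero. Write $Wg=(E_g,H_g)\in X$. Integration by parts on the sphere gives
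\begin{equation}\label{rot}
v_{\theta\times\nabla_{\Sp}\psi}=x\times\nabla v_\psi .
\end{equation}
Thus $WG_\pm\subset X_\pm$. The unitary map $g\mapsto\theta\times g$ takes $G_+$ onto $G_-$ and replaces $(E_g,H_g)$ by $(H_g,-E_g)$. So the restrictions of $W$ to $G_+$ and $G_-$ have the same singular values $\tilde s_j$. We claim that, for $0<\eps<1$,
\begin{equation}\label{compare}
c_\eps s_{j+1}((1-\eps)K)\le\tilde s_j\le C_\eps s_j((1+\eps)K).
\end{equation}

Let $g=\nabla_{\Sp}\psi$. Then $H_g=x\times\nabla v_\psi$ and $E_g=(i/k)\curl H_g$. Hence $\|Wg\|_X\le C_\eps\|v_\psi\|_{L^2((1+\eps)K)}$. Since $\|\psi\|\le\|g\|$, the upper bound follows. For the lower bound, let $\phi\in L^2(\Sp^2)$ have mean zero and put $g=\nabla_{\Sp}\Delta_{\Sp}^{-1}\phi$. The map $\phi\mapsto g$ is injective, and $\|g\|\le\|\phi\|$. Applying \eqref{rot} twice gives $v_\phi=(x\times\nabla)\cdot H_g$. Therefore $\|v_\phi\|_{L^2((1-\eps)K)}\le C_\eps\|Wg\|_X$. As $\phi$ runs over a subspace of codimension one, \eqref{compare} is proved.

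By Lemma \ref{lem_pm} and \eqref{coercive}, for some $N$ there are closed subspaces $G'_\pm\subset G_\pm$ of codimension at most $N$ on which $\pm q(Wg)\ge c\|Wg\|_X^2$. Testing $A$ on $G'_+$ gives $\lambda_j^+\ge\kappa c\,\tilde s_{j+N}^{\,2}$. Conversely, let $g=g_++g_-$ with $g_+\in G_+$ and $g_-\in G'_-$. Then
\[
q(Wg)\le C\|Wg_+\|_X^2+2C\|Wg_+\|_X\|Wg_-\|_X-c\|Wg_-\|_X^2\le C'\|Wg_+\|_X^2 .
\]
Since $\|g_+\|\le\|g\|$, the min--max principle gives $\lambda^+_{j+N}\le\kappa C'\tilde s_j^{\,2}$. Exchanging the signs gives the same bounds for $\lambda_j^-$. Now \eqref{law} follows from \eqref{compare} and Theorem \ref{thm_herg} as $\eps\to0$.
\end{proof}

\section{Computing the constant}
For $\zeta\in\Sigma$, the set $K_\zeta=\{\zeta\cdot x:x\in K\}\subset\C$ is a copy of the shadow of $K$ on the plane spanned by the real and imaginary parts of $\zeta$. When $d=3$, we identify $Q$ with $\Sp^2$ through the oriented normal of this plane.

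\begin{proposition}\label{prop_const}
{\rm(i)} We have $e^{\varphi_K(\zeta)}\le\operatorname{cap}K_\zeta$, where $\operatorname{cap}$ is logarithmic capacity. If $K$ is an ellipsoid and $\alpha,\beta$ are the semi-axes of $K_\zeta$, then $e^{\varphi_K(\zeta)}=(\alpha+\beta)/2$.

{\rm(ii)} For $d=3$,
\begin{equation}\label{three}
\log\cC(K)=\int_{\Sp^2}\Big(\varphi_K-\frac12|\nabla_{\Sp}\varphi_K|^2\Big)d\theta .
\end{equation}
Moreover, $\cC(K)$ is at most half the mean width of $K$. In particular it is less than the circumradius unless $K$ is a ball.
\end{proposition}
\begin{proof}
(i) Let $p_n$ be the monic Chebyshev polynomial of degree $n$ for $K_\zeta$. Then $p_n(\zeta\cdot x)$ is harmonic, with leading part $(\zeta\cdot x)^n$. Since $\max_{K_\zeta}|p_n|^{1/n}\to\operatorname{cap}K_\zeta$, the inequality follows.

An ellipse with semi-axes $\alpha,\beta$ has capacity $(\alpha+\beta)/2$. Let $K$ be an ellipsoid centred at the origin. One of its central plane sections projects onto $K_\zeta$. So, after multiplying $\zeta$ by a number of modulus one, we find in $K$ a curve $x(t)=x'\cos t+x''\sin t$ with $\zeta\cdot x(t)=\alpha\cos t+i\beta\sin t$. For every $w\in\cH_{<n}$, the coefficient of $e^{int}$ in $(\zeta\cdot x(t))^n+w(x(t))$ is $((\alpha+\beta)/2)^n$. This gives the opposite inequality.

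(ii) The identification of $Q$ with $\Sp^2$ commutes with rotations, so it is conformal. Hence $\omega=2\,d\theta$ and $dd^c\varphi=2\Delta_{\Sp}\varphi\,d\theta$. An integration by parts turns \eqref{energy} into \eqref{three}.

The capacity of a plane convex body is at most its perimeter divided by $2\pi$, which is half its mean width. The average of the mean widths of the shadows is the mean width of $K$. The bound now follows from (i), \eqref{three} and Jensen's inequality.
\end{proof}

Consider the spheroid with semi-axes $a,a,c$, and put $t=\theta_3$. The shadow in the direction $\theta$ has semi-axes $a$ and $\beta=(c^2+(a^2-c^2)t^2)^{1/2}$. So $\varphi_K=\log((a+\beta)/2)$, and a direct computation gives
\[
t\varphi_K'+\frac12(1-t^2)(\varphi_K')^2=\frac{\beta^2-c^2}{2\beta^2}.
\]
Integrating the first term of \eqref{three} by parts in $t$, we obtain
\[
\log\cC(K)=\log a-\frac12+\frac{c^2}2\int_0^1\frac{dt}{c^2+(a^2-c^2)t^2}.
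\]
For $c<a$ this is \eqref{oblate}. As the spheroid flattens to a disc of radius $a$, $\cC(K)\to a/\sqrt e$. For a needle, that is, as $a/c\to0$, we have $\cC(K)\sim\sqrt{2ac/e}$.

\appendix
\section{A compactness lemma for Maxwell's equations}
We keep the notation of Section 5 and put $\Omega=B\setminus K$. We use Weber's theorem \cite{W}: in a bounded Lipschitz domain, $H_0(\curl)\cap H(\dv)$ is compactly embedded in $L^2$.

\begin{lemma}\label{lem_A}
There is $C>0$ such that, along every weakly null sequence in $X$,
\[
\|E^s\|_{L^2(\Omega)}\le C\|E^i\|_{L^2(K)}+o(1),\qquad
\|H^s\|_{L^2(\Omega)}\le C\|H^i\|_{L^2(K)}+o(1).
\]
\end{lemma}
\begin{proof}
By well-posedness and interior regularity, the incident fields tend to zero locally uniformly in the interior of $K$. The scattered fields do so in $\R^3\setminus K$.

Let $\rho$ be the Minkowski functional of $K$. The map $\Psi(x)=x/\rho(x)^2$ is bi-Lipschitz from $\{1\le\rho\le2\}$ onto $\{1/2\le\rho\le1\}$, and it fixes each point of $\partial K$. Take a smooth function $\chi$, supported in $\{\rho<2\}$ and equal to $1$ near $K$. Put $\tilde E=\chi\Psi^*E^i$ in $\Omega$, where $E^i$ is pulled back as a $1$-form. Pull-back commutes with exterior differentiation. So $\tilde E\in H(\curl,\Omega)$, and it has the same tangential trace on $\partial K$ as $E^i$. Since $\Psi$ maps the support of $\nabla\chi$ into the interior of $K$,
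\begin{equation}\label{ext}
\|\tilde E\|_{L^2(\Omega)}\le C\|E^i\|_{L^2(K)},\qquad
\|\curl\tilde E\|_{L^2(\Omega)}\le C\|H^i\|_{L^2(K)}+o(1).
\end{equation}

The field $F=\chi E^s+\tilde E$ tends weakly to zero in $H_0(\curl,\Omega)$. Write $F=F'+\nabla\psi$ with $\psi\in H^1_0(\Omega)$ and $\dv F'=0$. By Weber's theorem, $F'\to0$ in $L^2(\Omega)$. Since $\dv E^s=0$, the inner products in $L^2(\Omega)$ satisfy
\[
(E^s,F)=(E^s,F')\to0,\qquad (H^s,\curl F)=-ik\,(E^s,F)\to0 .
\]
Up to terms that tend to zero in $L^2(\Omega)$, we have $F=E^s+\tilde E$ and $\curl F=ikH^s+\curl\tilde E$. Hence
\[
\|E^s\|_{L^2(\Omega)}\le\|\tilde E\|_{L^2(\Omega)}+o(1),\qquad
k\|H^s\|_{L^2(\Omega)}\le\|\curl\tilde E\|_{L^2(\Omega)}+o(1).
\]
Together with \eqref{ext}, this proves the lemma.
\end{proof}

\end{document}
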